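# Cables of amphichiral knots, graph knots, and the stable 4-genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the connected sum of $n$ copies of a $(p,1)$-cable of the figure-eight knot, $p\ge2$, has topological 4-genus at least $n/24$, although these knots are rationally slice. We also show that the topological 4-genus grows linearly in every non-torsion direction of the group generated by graph knots and iterated cables of the figure-eight knot. This answers Livingston's question on the stable 4-genus for these knots, and gives a quantitative form of Rudolph's conjecture. In addition, if a knot is not algebraically slice, then all but finitely many of its $(p,1)$-cables have positive stable 4-genus. The proofs use $L^2$-signatures of two-step nilpotent quotients of the commutator subgroup.

## 1. Introduction

By a theorem of Casson and Gordon [CG83], the closed monodromy of a fibered ribbon knot extends over a handlebody. Miyazaki [Miy94] deduced that two families of knots, which include algebraically slice knots, are not ribbon.

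The first family consists of nontrivial combinations of iterated torus knots. It is tied to Rudolph's conjecture [Rud76] that algebraic knots are linearly independent in concordance; see [Lit79, LM83, HKL12, CKP23]. The second consists of the $(2n,1)$-cables of fibered negative-amphichiral knots with irreducible Alexander polynomial. These are rationally slice [KW18]. For the figure-eight knot $E$, Floer homology and gauge theory show that every nontrivial cable has infinite order in smooth concordance [HKPS22, DKMPS24, KPT24, KPT25]; see also [Hak26].

In this article we ask how far these knots are from being slice. Let $g_4$ denote the topological, locally flat, 4-genus. It is a lower bound for the smooth 4-genus and for the 4-dimensional clasp number. Livingston [Liv10] introduced the *stable 4-genus*
$$g_{st}(K)=\lim_{n\to\infty}\frac{g_4(nK)}{n}$$
and asked whether it vanishes only on knots of finite order. Our first result covers Miyazaki's second family, without the fiberedness assumption.

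**Theorem 1.1.** *Let $J$ be a negative-amphichiral knot whose Alexander polynomial is nonconstant and irreducible, for instance the figure-eight knot. For integers $a_2,a_3,\dots$, almost all zero,*
$$g_4\Big(\mathop{\#}_{p\ge2}a_pJ_{p,1}\Big)\ \ge\ \frac1{24}\max_p|a_p|.$$

Since $g_4(E_{p,1})\le1$ by [FMP22], we get $\frac1{24}\le g_{st}(E_{p,1})\le1$ for all $p\ge2$.

We know of no earlier rationally slice knot with positive stable 4-genus, even in the smooth category. Signatures, $\tau$ and $\Upsilon$ vanish on such knots. The real Frøyshov estimate of [KPT25] is the same for all multiples of a given cable. Miller's amphichiral knots of large 4-genus [Mil22] have order two.

To state our main theorem, fix a set of negative-amphichiral knots, called *seeds*. We require their Alexander polynomials to be nonconstant, irreducible and pairwise distinct. We also require that no quotient of two distinct roots of one of these polynomials is a root of unity. The empty set and $\{E\}$ are allowed.

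Let $\mathcal K$ be the class of knots built from the unknot and the seeds by cabling and connected sum. With no seeds, $\mathcal K$ is the class of *graph knots*. We call such a construction *reduced* if it never takes a $(p,\pm1)$-cable of the unknot, and none of its connected sums contains two summands of the form $J$ and $-J$. Here $-J$ is the reversed mirror image.

**Theorem 1.2.** *Let $K_1,\dots,K_k\in\mathcal K$ be given by reduced constructions whose last step is a cabling, and suppose that $K_i\ne\pm K_j$ for $i\ne j$. Then there is a constant $c>0$ such that, for all integers $a_1,\dots,a_k$,*
$$g_4(a_1K_1\#\cdots\#a_kK_k)\ \ge\ c\,\big(|a_1|+\dots+|a_k|\big).$$

Deleting a pair $J,-J$ from a construction changes the knot by a ribbon concordance. Hence every knot in $\mathcal K$ is ribbon concordant to a reduced one. A sum of seeds has order at most two, and algebraic knots are reduced iterated cables with positive parameters. We obtain the following.

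**Corollary 1.3.**

1. *A knot $K\in\mathcal K$ has $g_{st}(K)=0$ if and only if $K\#K$ is smoothly slice.*
2. *A graph knot has $g_{st}(K)=0$ if and only if it is ribbon.*
3. *The inequality of Theorem 1.2 holds for any distinct nontrivial algebraic knots $K_1,\dots,K_k$.*

The method also applies to arbitrary companions.

**Theorem 1.4.** *Let $J$ be any knot that is not algebraically slice. Then*
$$\liminf_{p\to\infty}\,g_{st}(J_{p,1})\ \ge\ \frac1{8\deg\Delta_J}.$$

Our main tool is the twisting inequality, Theorem 3.3. The longitude of a companion knot is a product of commutators in the commutator subgroup, so metabelian representations kill it. We let it act as a scalar $e^{2\pi i\theta}$ in a representation of Heisenberg type. The twisting of a cable space along this longitude then contributes a multiple of $\theta(1-\theta)$ to an $L^2$-signature. A surface of genus $g$ imposes only $O(g)$ relations among the longitudes beyond those visible in the Alexander module. This leaves enough freedom in $\theta$ to make the signature large.

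The use of $L^2$-signatures in concordance is due to Cochran, Orr and Teichner [COT03]. We rely on Cha's application of them to the 4-genus [Cha08], and on the amenable versions in [CO12, Cha14]. Earlier genus bounds for algebraically slice knots include [Gil82, Liv10, CMP21]. The idea of outweighing the Cheeger–Gromov constant, used for Theorem 1.4, comes from [CT07]. The Riesz product estimate in Section 4.1 is modeled on Drury's [Dru70].

## 2. Some topological facts

Homology has rational coefficients unless stated otherwise, and $\Lambda=\mathbb Q[t^{\pm1}]$.

### 2.1. Cabling expressions

A *sum* is a finite connected sum of terms. The empty sum is the unknot. A *term* is either a *leaf*, which may be any knot, or the $(p,q)$-cable of a sum, with $p\ge2$ and $\gcd(p,q)=1$. In the second case, that sum is the *companion* of the term.

Fix an expression of a knot $K$ as a sum. Its *nodes* are the leaves and the cabling operations. For a node $x$, let $K_x$ be the leaf itself or the torus knot $T_{p,q}$, respectively. The *winding number* $w(x)$ is the product of the indices $p$ of the cablings applied after $x$.

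Each $(p,q)$-cabling $x$ has two *marks*, with the following data.

| mark | longitude of | side | winding number | twist |
|---|---|---|---|---|
| outer | the cabled knot | $x$ and the nodes of its companion | $w(x)$ | $1/pq$ |
| inner | the companion | the nodes of the companion | $p\,w(x)$ | $-p/q$ |

Let $M$ be the zero-surgery on $K$. Tori cut $M$ into cable spaces, leaf exteriors, and pieces of the form (planar surface)$\times S^1$ in which $S^1$ is a meridian.

In a cable space, the Seifert fiber is $pq\mu'+\lambda'$ on the outer torus and $q\mu+p\lambda$ on the inner torus. Thus the twist of the outer mark is the change of slope from the meridian to the fiber. The twist of the inner mark is the change from the fiber back to the meridian.

### 2.2. Longitudes as bivectors

Let $A_J$ be the rational Alexander module of a knot $J$. The longitude of $J$ is a product $\prod[a_i,b_i]$ of commutators of curves on a Seifert surface. The bivector $\omega_J=\sum a_i\wedge b_i\in\wedge^2A_J$ is invariant under the deck transformation. By Milnor duality [Mil68], it defines a nondegenerate alternating form on $A_J^*$.

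Let $A$ be the first homology of the infinite cyclic cover of $M$. The satellite formula [LM85] gives
$$A=\bigoplus_x\ \bigoplus_{i\in\mathbb Z/w(x)}A_{x,i},\qquad A_{x,i}\cong A_{K_x}.$$
Here $t$ sends $A_{x,i}$ to $A_{x,i+1}$, and $t^{w(x)}$ acts as the deck transformation of $K_x$. Write $\omega_{x,i}$ for the copy of $\omega_{K_x}$ in $\wedge^2A_{x,i}$.

The longitude of a mark of winding number $w$ has $w$ lifts up to free homotopy, indexed by $j\in\mathbb Z/w$. The standard Seifert surface of a satellite shows that the $j$th lift has bivector $\sum\omega_{x,i}$. The sum runs over the nodes $x$ in the side of the mark and over $i\equiv j\pmod w$.

Fix a power $r$ of $2$. A *sheet* is a pair $y=(x,j)$ with $j\in\mathbb Z/\gcd(w(x),r)$. Grouping the summands above by sheets gives an orthogonal decomposition of $B=A^*$:
$$(B,\langle\,,\rangle)=\bigoplus_y\,(B_y,\langle\,,\rangle_y).$$
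For a set $T$ of sheets, write $B_T=\bigoplus_{y\in T}B_y$.

From now on we replace each mark of winding number $w$ and twist $\tau$ by $\gcd(w,r)$ marks $e$, indexed by $j\in\mathbb Z/\gcd(w,r)$. Each of them has:

- winding number $w_e=w$ and twist $\tau_e=\tau$;
- *weight* $\tilde\tau_e=\tau/\gcd(w,r)$;
- a *side* $S_e$, consisting of the sheets $(x,j')$ with $x$ in the old side and $j'\equiv j\pmod{\gcd(w,r)}$.

Any two sides are nested or disjoint, and $t$ permutes the sheets and the marks.

**Lemma 2.1.** *If $\Delta$ is a symmetric irreducible polynomial and $w$ is odd, then $\Delta(s^w)$ has a symmetric irreducible factor of multiplicity one.*

*Proof.* The polynomial $\Delta(s^w)$ is squarefree. Its irreducible factors have degrees $d_i\deg\Delta$, with $\sum d_i=w$. The nonsymmetric factors come in pairs of equal degree, and $w$ is odd. ∎

### 2.3. The 4-manifold of a surface

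Suppose that $K$ bounds a locally flat surface of genus $g$ in $B^4$. By [Cha08, Proposition 5.1], $M$ bounds a compact connected oriented topological 4-manifold $W$ such that $H_1(M;\mathbb Z)\to H_1(W;\mathbb Z)$ is an isomorphism and $b_2(W)=2g$. In particular $\chi(W)=2g$. Let $X$ be the infinite cyclic cover of $W$.

**Lemma 2.2.**

1. *The space $H_1(X)$ is finite-dimensional. The module $H_2(X)$ is the sum of $\Lambda^{2g}$ and a torsion module on which $t^r-1$ is invertible.*
2. *The kernel $P$ of $A\to H_1(X)$ contains a submodule $P_0$, isotropic for the Blanchfield form, such that $P/P_0$ is generated by $2g$ elements.*
3. *The image of $H^1(X)\to B$ is isotropic.*

*Proof.* The map $t-1$ is onto on $H_1(X;\mathbb Z)$. So this module is annihilated by an integer polynomial with value $1$ at $t=1$. Such a polynomial has no root of unity of $2$-power order among its roots.

By duality, the torsion of $H_2(X)$ is isomorphic to the conjugate of $H_1(X,\partial X)$, which is a quotient of $H_1(X)$. The Euler characteristic shows that $H_2(X)$ and $H_2(X,\partial X)$ have rank $2g$. This proves (1).

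The module $P$ is the image of $H_2(X,\partial X)$. Let $P_0$ be the image of its torsion submodule. For a torsion class $z$, the Blanchfield pairing of $\partial z$ with $a\in A$ depends only on the image of $a$ in $H_1(X)$. This proves (2).

Finally, the class in $H_2(X)$ of the capped Seifert surface is $t$-invariant, so it vanishes by (1). This proves (3). ∎

Put $N=\pi_1X$ and $N_2=\ker(N\to H_1(X))$. The five-term exact sequence [Sta65] gives a natural homomorphism
$$N_2\longrightarrow\operatorname{coker}\big(H_2(X)\to\wedge^2H_1(X)\big),\qquad [a,b]\longmapsto a\wedge b.$$
It is invariant under conjugation by $N$, and it is $t$-equivariant.

Choose a sum $H$ of primary components of $H_1(X)$, regarded as a quotient module. We define:

- $I\subset B$, the image of $H^*$;
- $V$, the largest quotient of $\operatorname{coker}(H_2(X)\to\wedge^2H)$ on which $t^r$ is unipotent.

For a rational-valued function $u$ on the sheets, let $b_u$ be the restriction to $I$ of the form $\sum_yu(y)\langle\,,\rangle_y$. We may regard $b_u$ as a $t^r$-invariant element of $\wedge^2H$. Let $v(u)$ be its image in $V$.

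**Lemma 2.3.** *The space of forms $b_u$ with $v(u)=0$ has dimension at most $2gr$.*

*Proof.* By Lemma 2.2(1), the image of $H_2(X)$ in the $(t^r-1)$-primary part of $\wedge^2H$ is generated by $2g$ elements. It is therefore a sum of at most $2g$ cyclic $\Lambda$-modules. The $t^r$-invariant part of a cyclic module has dimension at most $r$. ∎

The lifted longitudes belonging to a mark $e$ form a finite orbit of $t^r$. Since $t^r$ is unipotent on $V$, they all have the same image there, namely
$$\lambda_e=\frac{\gcd(w_e,r)}{w_e}\,v(1_{S_e}).\tag{2.1}$$
Let $\mathbb L\subset V$ be the free abelian group generated by the $\lambda_e$.

## 3. Review of the $\rho$-invariant and the twisting inequality

### 3.1. Signatures with a central character

Fix a prime $\ell$. A *coefficient system* on a connected manifold is a homomorphism $\varphi$ from its fundamental group to a countable group $\Gamma$ with a specified central element $z$ of order $\ell$.

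Consider the summand of the group von Neumann algebra $\mathcal N\Gamma$ on which $z=e^{2\pi i/\ell}$, with its trace normalized to be $1$ on the identity. For a compact oriented 4-manifold $Y$, let $\sigma(Y;\varphi)$ be the $L^2$-signature with coefficients in this summand. We use four properties.

- It satisfies Novikov additivity, as in [COT03, Section 5].
- It does not change when $\Gamma$ is enlarged with $z$ remaining central.
- It does not change when $z$ is replaced by $z^{-1}$, by complex conjugation.
- It equals $\sigma(Y)$ when $Y$ is closed.

For smooth $Y$, the last property is the center-valued form of Atiyah's $L^2$-index theorem [Lü02]. The topological case follows, since a multiple of $Y$ is bordant over $B\Gamma$ to a smooth manifold.

Two coefficient systems are *equivalent* if they agree after an isomorphism between the subgroups $\langle\operatorname{im}\varphi,z\rangle$ that sends $z$ to $z^{\pm1}$.

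**Lemma 3.1.** *There is a real-valued invariant $\rho(M,\varphi)$ of closed oriented 3-manifolds with coefficient systems, up to equivalence, with the following properties. It is additive over components, it changes sign with the orientation, and*
$$\rho(\partial Y,\varphi)=\sigma(Y;\varphi)-\sigma(Y).$$

*Proof.* At first, allow only equivalences with $z\mapsto z$. Form the rational vector space spanned by equivalence classes of connected pairs $(M,\varphi)$, modulo $[-M]=-[M]$.

Suppose that the boundary of a possibly disconnected $Y$ vanishes in this space. Then the boundary components of $Y\sqcup Y$ can be glued in pairs, compatibly with their coefficient systems. The coefficient groups form a graph of groups in which every edge group contains $z$. Its fundamental group contains the vertex groups, and $z$ is central in it. Applying the four properties to the resulting closed manifold gives $\sigma(Y;\varphi)=\sigma(Y)$.

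So the stated formula defines a linear functional on the span of the boundaries. Extend it to the whole space, and average it over the involution $z\mapsto z^{-1}$. ∎

For $\ell=2$ we make the specific choice $\rho=2\rho^{(2)}_\Gamma-\rho^{(2)}_{\Gamma/\langle z\rangle}$, where $\rho^{(2)}$ is the Cheeger–Gromov invariant. Their estimate [ChG85] bounds eta invariants by a constant times the volume, with the constant depending only on the local geometry. Hence for each closed 3-manifold there is a constant $C$ such that $|\rho|\le Cd$ on all its covers of degree $d$, for all coefficient systems with $\ell=2$.

Our groups $\Gamma$ will come with a homomorphism to $\mathbb Z$. Write $\psi$ for its composite with $\varphi$, viewed as a coefficient system with values in $\mathbb Z\times\mathbb Z/\ell$. Set
$$D(M)=\rho(M,\varphi)-\rho(M,\psi).$$
Then $D(\partial Y)=\sigma(Y;\varphi)-\sigma(Y;\psi)$.

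### 3.2. Circle bundles

Define $\beta\colon\mathbb R/\mathbb Z\to\mathbb R$ by $\beta(x)=x(1-x)$ for $0\le x\le1$.

**Lemma 3.2.** *Let $N_n$ be the circle bundle over $T^2$ with Euler number $n$, where $\ell\mid n$. Let $\varphi\colon\pi_1N_n\to\langle z\rangle\times\mathbb Z$ send the fiber to $z^k$, and suppose that $\psi\ne0$. Then $D(N_n)=\pm2n\beta(k/\ell)$, with a sign depending only on conventions.*

*Proof.* This is clear for $k=0$, so let $0<k<\ell$. Some number $c>0$ of copies of $N_n$ bound a smooth manifold $Y$ over $\mathbb Z/\ell\times\mathbb Z$. Cap off $Y$ with disk bundles to obtain a closed manifold $\widehat Y$. The $\ell$-fold cover of $Y$ extends to a cover of $\widehat Y$ branched along the union $F$ of the zero sections, and $[F]^2=\pm cn$.

By the $G$-signature theorem [CG78, Lemma 2.1], the relevant eigenspace of this branched cover has signature
$$\sigma(\widehat Y)-2[F]^2\beta(k/\ell).$$
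Apply this formula to the finite cyclic covers determined by $\psi$, divide by the degree, and pass to the limit. The disk bundles and their branched covers have bounded Betti numbers, so they contribute nothing. We obtain $\sigma(Y;\varphi)-\sigma(Y;\psi)=-2[F]^2\beta(k/\ell)$. ∎

### 3.3. The twisting inequality

We return to the setting of Section 2.3. Call a leaf $J$ *symmetric* if:

- $J$ is negative-amphichiral;
- $\Delta_J$ is irreducible;
- the map $\wedge^2A_J\to V$ factors through the coinvariants of the deck transformation of $J$.

**Theorem 3.3.** *Let $\theta\colon\mathbb L\to\mathbb R/\mathbb Z$ be a homomorphism. If all leaves are symmetric, then*
$$\Big|\sum_e\tilde\tau_e\,\beta\big(\theta(\lambda_e)\big)\Big|\le2g.\tag{3.1}$$
*For arbitrary leaves and $2\theta=0$, the left side is at most $2g+\sum_{\text{leaves }J}C(J)$, where $C(J)$ depends only on the knot $J$.*

*Proof.* Characters of prime order are dense in $\operatorname{Hom}(\mathbb L,\mathbb R/\mathbb Z)$, and the case $\theta=0$ is trivial. So we may assume that $\theta$ has prime order $\ell$.

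**Step 1: the upper bound.** Let $\Gamma$ be the quotient of $\pi_1W$ by the kernel of $N_2\to V/\ell\mathbb L_{(\ell)}$, where $\mathbb L_{(\ell)}$ is the localization of $\mathbb L$ at $\ell$.

The group $\Gamma$ has a normal series whose quotients are abelian with only $\ell$-primary torsion. For such groups, the $L^2$-Betti numbers of a finite free complex are bounded above by its mod $\ell$ Betti numbers ([CO12, Lemma 6.8] and [Cha14, Theorem 3.11]). Apply this to $W$ relative to a meridian. Together with duality, it shows that the $L^2$-Betti numbers of $W$ over $\Gamma$ vanish outside degree $2$.

Let $m$ be a multiple of $r$ and of $\ell\,w(x)pq$ for every cabling $x$. Let $W_m$ and $M_m$ be the $m$-fold cyclic covers, and let $\Gamma_m\subset\Gamma$ be the corresponding subgroup. The subgroup $\mathbb L/\ell\mathbb L$ is central in $\Gamma_m$. Dividing by $\ker\theta$ gives a coefficient system $\varphi$ on $W_m$. In it, each longitude belonging to $e$ maps to $z^{\ell\theta(\lambda_e)}$.

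With coefficients in $\varphi$ or in $\psi$, the $L^2$-homology of $W_m$ is concentrated in degree $2$. There it has dimension $\chi(W_m)=2gm$. Therefore
$$|D(M_m)|\le4gm.\tag{3.2}$$

**Step 2: untwisting.** The tori of Section 2.1 lift to tori on which $\psi\ne0$. These are $L^2$-acyclic for both $\varphi$ and $\psi$. Consider any cobordism obtained by gluing products (3-manifold)$\times I$ along thickened copies of such tori. By Mayer–Vietoris, its $L^2$-homology is carried by its boundary, so both twisted signatures vanish. Thus these cobordisms preserve $D$.

Each Seifert piece of $M_m$ is a product (surface)$\times S^1$. A mark $e$ accounts for $w_e/\gcd(w_e,r)$ tori in $M_m$. On each of them, the lifted fiber and the lifted meridian differ by
$$n_e=m\tau_e/w_e$$
longitudes. By the choice of $m$, this is an integer divisible by $\ell$.

Reglue along each such torus so as to undo this twist. Since $\varphi$ kills the $n_e$th power of the longitude, the coefficient system survives the regluing. The new manifold is cobordant, in the above way, to the disjoint union of the old manifold and the mapping torus of the regluing map. That mapping torus is the circle bundle $N_{\pm n_e}$, with the longitude as fiber. We send its remaining generator to $1$.

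Let $M'$ be the result of all the regluings. Lemma 3.2 gives
$$D(M_m)-D(M')=\pm2m\sum_e\tilde\tau_e\,\beta\big(\theta(\lambda_e)\big).\tag{3.3}$$

**Step 3: removing the leaves.** The manifold $M'$ is the union of a product $F_0\times S^1$ and cyclic covers of the leaf exteriors. Cut off each such cover. Cap both sides with $T^\circ\times S^1$, where $T^\circ$ is a once-punctured torus bounded by the longitude and $S^1$ is the lifted meridian.

If the longitude maps to $z^k$, enlarge the coefficient group by two new generators $a,b$ with $[a,b]=z^k$, commuting with the old group. The coefficient system then extends over the cap, and we put $\psi(a)=\psi(b)=0$. As in Step 2, $D(M')$ is the sum of the values of $D$ on the capped pieces.

The capped product has the form $F\times S^1$. The image of the circle generates an infinite cyclic direct factor of $\langle\operatorname{im}\varphi,z\rangle$, because $\psi$ is nonzero on the circle and zero on $F$. Reflecting the circle therefore preserves both coefficient systems up to equivalence. Hence $D(F\times S^1)=0$.

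For each leaf $J$, the capped pieces cover the fixed manifold $(S^3\smallsetminus\nu J)\cup(T^\circ\times S^1)$, with total degree $m$. When $\ell=2$, they contribute at most $2mC(J)$ in absolute value, by the Cheeger–Gromov estimate. Together with (3.2) and (3.3), this proves the second statement.

**Step 4: symmetric leaves.** Let $J$ be a symmetric leaf, and let $E'$ be one of the covers of its exterior. There is an orientation-reversing homeomorphism $h$ of the exterior that preserves the meridian and reverses the longitude. It lifts to $E'$. We claim that $h$ preserves the subgroup $\varphi^{-1}\langle z\rangle$ of $\pi_1E'$, and that $\varphi(h(x))=\varphi(x)^{-1}$ for $x$ in this subgroup.

Since $\Delta_J$ is irreducible, the map $A_J\to H_1(X)$ is zero or injective. Let $N_J$ be the commutator subgroup of the group of $J$.

Suppose the map is zero. Then $N_J$ maps into $N_2$, and we obtain an equivariant map $A_J\to V$. It vanishes, since no root of $\Delta_J$ has $2$-power order. So $\varphi^{-1}\langle z\rangle=N_J=\ker\varphi$, and the claim holds.

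Suppose the map is injective. Then $\varphi^{-1}\langle z\rangle$ lies in $\ker(N_J\to A_J)$. On this kernel, $\varphi$ factors through $\wedge^2A_J\to V$, and hence through the coinvariants of $\wedge^2A_J$.

The map $h$ commutes with the deck transformation, so it preserves the eigenlines $\mathbb Ce_\alpha$ of $A_J\otimes\mathbb C$. The coinvariants have the basis $e_\alpha\wedge e_{1/\alpha}$. Since $\omega_J$ is nondegenerate, all of its coordinates in this basis are nonzero. Since $h(\omega_J)=-\omega_J$, the map $h$ acts on the coinvariants by $-1$. The claim follows.

By the claim, $h$ induces an automorphism of $\langle\varphi(\pi_1E'),z\rangle$ that inverts $z$. Extend $h$ over the cap by exchanging the two generators of $\pi_1T^\circ$. This gives an orientation-reversing self-equivalence of the capped piece, for both $\varphi$ and $\psi$. So $D$ vanishes on it. Thus $D(M')=0$, and (3.1) follows from (3.2) and (3.3). ∎

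### 3.4. Proof of Theorems 1.1 and 1.4

For Theorem 1.4, let $K=nJ_{p,1}$. For Theorem 1.1, let $K$ be the given sum, and choose $p$ with $n=|a_p|$ maximal. After replacing $K$ by $-K$, we may assume $a_p=n$. Write $p=rw$, with $r$ a power of $2$ and $w$ odd, and put $s=t^r$. Let $H$ be the $\Delta_J(t^p)$-primary part of $H_1(X)$.

We first check that all leaves are symmetric in the setting of Theorem 1.1. The polynomial $\Delta_J$ has no root on the unit circle, because a simple root there would make the signature function jump. So its roots have a common positive Weil height $h_0$, and the roots of $\Delta_J(t^{p'})$ have height $h_0/p'$. These polynomials are therefore pairwise coprime. It follows that the summands with $p'\ne p$ map to zero in $H$, and their marks have $\lambda_e=0$. For the remaining summands, $t^p$ is semisimple on $\wedge^2A_J$ and unipotent on $V$. So every leaf is symmetric.

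In both settings, the $n$ copies of $J_{p,1}$ have $nr$ inner marks. The side of each is a single sheet $y$, and $(B_y,\langle\,,\rangle_y,s)$ is the isometric structure of $J_{w,1}$.

There is a symmetric irreducible polynomial $\delta(s)$ such that the $\delta$-primary part of $B_y$ has no invariant Lagrangian. Let $k$ be the length of this part as a $\mathbb Q[s^{\pm1}]$-module. For Theorem 1.1, Lemma 2.1 provides $\delta$ with $k=1$. For Theorem 1.4, we use that $J_{w,1}$ is not algebraically slice when $J$ is not and $w$ is odd [CLR08]. In that case $k\le\deg\Delta_J$.

By Lemma 2.2(2), the $\delta$-primary part of $I$ has length at least $nrk/2-2grk$.

Let $d$ be the dimension of the span of the $nr$ forms $b_{1_y}$. Choose $d$ sheets whose forms are a basis. Let $I_0\subset I$ consist of the elements that vanish on these sheets. All the forms $b_{1_y}$ vanish on $I_0$, so $I_0$ projects to an isotropic submodule of each $B_y$. The $\delta$-primary part of each projection has length at most $(k-1)/2$. Hence
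$$\frac{nrk}2-2grk-dk\le\frac{nr(k-1)}2,$$
that is, $d\ge nr/2k-2gr$. By Lemma 2.3,
$$\operatorname{rank}\mathbb L\ \ge\ r\Big(\frac n{2k}-4g\Big).\tag{3.4}$$

The class of each outer mark is $w$ times the sum of the classes of the inner marks of the same summand. So the inner marks generate $\mathbb L$. Choose among them a basis of $\mathbb L/2\mathbb L$, and let $\theta$ be $\frac12$ on this basis.

Let $\nu\ge\operatorname{rank}\mathbb L$ be the number of inner marks on which $\theta=\frac12$. At most $\nu$ outer marks have $\theta=\frac12$. Inner marks have weight $-p/r$ and outer marks have weight $1/p$. So the left side of (3.1) is at least
$$\frac\nu4\Big(\frac pr-\frac1p\Big)\ \ge\ \frac{\nu(p-1)}{4r}\ \ge\ \frac{p-1}4\Big(\frac n{2k}-4g\Big).$$
Theorem 3.3 now gives
$$(p+1)\,g\ \ge\ \Big(\frac{p-1}{8k}-C(J)\Big)n.$$
Letting $p\to\infty$ proves Theorem 1.4. For Theorem 1.1, we have $k=1$ and the term $C(J)$ is absent. Therefore
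$$g\ \ge\ \frac{p-1}{8(p+1)}\,n\ \ge\ \frac n{24}.\qquad∎$$

## 4. Cancellation of twists and the proof of Theorem 1.2

Suppose that Theorem 1.2 fails. Then there is a sequence of knots $K$ with $g/n\to0$, where $g=g_4(K)$ and $K$ is a sum of $n\ge1$ knots from the list $\pm K_1,\dots,\pm K_k$ that never uses both signs of the same $K_i$. Passing to multiples, we may assume $n\to\infty$. We call these $n$ terms the *summands*. Implied constants in this section depend only on $K_1,\dots,K_k$.

Let $r$ be the largest power of $2$ that divides some winding number in these expressions, and take $H=H_1(X)$. By the hypothesis on seeds, $1$ is the only root of unity that is an eigenvalue on $\wedge^2A_J$ for a leaf $J$. Hence all leaves are symmetric, and (3.1) holds.

### 4.1. Most twists cancel

Two marks $e,e'$ are in the same *class* if $\lambda_e=\pm\lambda_{e'}$. Let $Z\subset V$ be the span of those $\lambda_e$ whose class has nonzero total weight.

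**Lemma 4.1.** *We have $\dim Z=o(n)$.*

*Proof.* The Fourier series of $\beta$ is
$$\beta(x)=\sum_{j\ge1}\frac{1-\cos2\pi jx}{\pi^2j^2}.$$
Möbius inversion gives $1-\cos2\pi x=\pi^2\sum_j\mu(j)j^{-2}\beta(jx)$. Applying (3.1) to all the characters $j\theta$, we see that
$$\Phi(\theta)=\sum_e\tilde\tau_e\big(1-\cos2\pi\theta(\lambda_e)\big)$$
satisfies $|\Phi|\le33g$ on the torus $\operatorname{Hom}(\mathbb L,\mathbb R/\mathbb Z)$.

Choose a basis $\lambda_1,\dots,\lambda_d$ of $Z$ from classes with nonzero total weights $c_1,\dots,c_d$. The weights have bounded denominators, so $|c_j|\ge c_0$ for a constant $c_0>0$. For $0<a\le\frac12$, the Riesz product
$$R(\theta)=\prod_{j=1}^d\big(1+2a\operatorname{sgn}(c_j)\cos2\pi\theta(\lambda_j)\big)$$
is a probability density. Its Fourier coefficient at $\pm\lambda_j$ is $a\operatorname{sgn}(c_j)$. At every other nonzero element of $\mathbb L$, its coefficient is at most $a^2$ in absolute value. Therefore
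$$ac_0d-a^2\sum_e|\tilde\tau_e|\ \le\ \Big|\int\Phi\cdot(R-1)\Big|\ \le\ 66g.$$
Thus $d=O(an+g/a)$. Since $g=o(n)$ and $a$ is arbitrary, the lemma follows. ∎

### 4.2. Splitting sets

The subspace $I$ is only approximately Lagrangian. We now extract exact statements that hold away from $o(n)$ summands. Call a function on the sheets, or a vector of $B$, *local* if it is supported on at most two summands.

**Lemma 4.2.** *There is a set of $o(n)$ summands, called bad, and a $t$-invariant isotropic subspace $L\subset B$ with the following property. Let $u$ be a local function that vanishes on the bad summands and has $v(u)\in Z$. Then $L\cap B_T$ is Lagrangian in $B_T$ for every level set $T=u^{-1}(c)$ with $c\ne0$.*

*Proof.* By Lemma 2.2, $I$ is isotropic and $\dim I^\perp/I=O(g)$. Here we use that $A$ is annihilated by a fixed polynomial.

By Lemmas 2.3 and 4.1, the forms $b_u$ with $u$ local and $v(u)\in Z$ span a space of dimension $o(n)$. Choose a basis consisting of such forms, and declare bad the summands that support the corresponding functions. Let $I_0\subset I$ consist of the elements that vanish on these summands. Then $I_0$ is $t$-invariant, $\dim I_0^\perp/I_0=o(n)$, and
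$$uI_0\subset I_0^\perp\quad\text{for all local }u\text{ with }v(u)\in Z.\tag{4.1}$$

Next consider the span, in $I_0^\perp/I_0$, of the local vectors of $I_0^\perp$. Choose a basis consisting of local vectors, and declare their summands bad as well. Call the remaining summands *good*.

Let $L$ be spanned by the local vectors of $I_0^\perp$ that are supported on good summands. Each of these vectors is congruent modulo $I_0$ to a vector supported on bad summands. So any two of them are orthogonal, and $L$ is isotropic.

Now let $u$ be as in the statement, with support $T_0$. Put $L_0=I_0^\perp\cap B_{T_0}=L\cap B_{T_0}$. The projection of $I_0$ to $B_{T_0}$ is the orthogonal complement $L_0^\perp$ of $L_0$ in $B_{T_0}$. By (4.1),
$$uL_0^\perp\subset L_0\subset L_0^\perp.$$
Since $u$ is invertible on $B_{T_0}$, the space $L_0$ is Lagrangian and $u$-invariant. It is therefore a sum of Lagrangians in the eigenspaces of $u$. ∎

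We say that a set $T$ of sheets *splits* if $L\cap B_T$ is Lagrangian in $B_T$. In that case the projection to $B_T$ preserves $L$, because $L$ is isotropic. It follows that splitting sets are closed under intersection, union and difference. They are also permuted by $t$.

A mark is *good* if it lies in a good summand, and *bad* otherwise. A good mark is *essential* if its side does not split. By Lemma 4.2 and (2.1), an essential mark has $\lambda_e\notin Z$. So its class has total weight zero.

**Lemma 4.3.** *Let $e$ be essential, and let $e'$ be a good mark in its class. Then $e'$ is essential, the symmetric difference $S_e\triangle S_{e'}$ splits, and $w_e=w_{e'}$. The class does not contain three good marks with pairwise disjoint sides.*

*Proof.* Let $o$ and $o'$ be the odd parts of $w_e$ and $w_{e'}$. For a suitable sign, the function
$$u=1_{S_e}/o\pm1_{S_{e'}}/o'$$
has $v(u)=0$. So its nonzero level sets split, and $S_e$ is not a union of them. If the sides are disjoint, this forces $u$ to take the same value on both. If they are nested, it forces $u$ to vanish on the smaller one. In either case $o=o'$ and $S_e\triangle S_{e'}$ splits. Hence $e'$ is essential.

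If $S,S',S''$ are pairwise disjoint and both $S\cup S'$ and $S\cup S''$ split, then $S$ splits. This proves the last statement.

Finally, suppose that $w_{e'}$ has more factors of $2$ than $w_e$. Some power of $t$ then fixes $S_e$ and moves $S_{e'}$ to a disjoint set $S''$. The set $S_e\triangle S''$ splits too. If $S_{e'}$ is disjoint from $S_e$, then $S_e$ splits by the previous paragraph. If $S_{e'}\subset S_e$, then
$$S_{e'}=(S_e\smallsetminus S'')\smallsetminus(S_e\smallsetminus S_{e'})$$
splits. Both conclusions are false. By symmetry, $w_e=w_{e'}$. ∎

Call a good summand *clean* if no class of an essential mark in it contains a bad mark. The class of an essential mark in a clean summand consists of essential marks with one winding number. Its **twists therefore sum to zero**.

Only $o(n)$ classes contain bad marks, and the class of an essential mark meets at most two good summands. So all but $o(n)$ summands are clean. Call two good summands *neighbors* if they contain essential marks of the same class. Each good summand has $O(1)$ neighbors. Hence, for large $n$,

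$$\text{there is a clean summand all of whose neighbors are clean.}\tag{4.2}$$

We will also use the following observation. Let $e,e'$ be as in Lemma 4.3, and let $T\supset S_e$ be a splitting set. Intersecting $S_e\triangle S_{e'}$ with $T$ shows that
$$S_{e'}\cap T\text{ does not split.}\tag{4.3}$$
In particular, $S_{e'}$ meets $T$ and does not contain it.

### 4.3. Balanced families

Like a mark, a term or a companion of winding number $w$ has $\gcd(w,r)$ lifts, each of which is a set of sheets. In this subsection, "term" and "companion" refer to such lifts, and each represents a knot. A companion is a disjoint union of terms, which we call its *constituents*. The *height* of a term is the largest number of nested cablings in it.

A *balanced family* is a set of pairwise disjoint terms in clean summands such that:

- they have the same winding number;
- their union splits;
- in each class of essential marks, the twists of the outer marks of the members sum to zero.

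**Proposition 4.4.** *The members of a balanced family can be divided into pairs, each representing two knots of the form $J$ and $-J$.*

*Proof.* We use induction on the maximal height. Let $w$ be the common winding number. We first prove two statements about a companion $C$ that lies, at any depth, inside a member of the family.

**Claim 1.** *No nonempty union $T$ of constituents of $C$ splits.*

Suppose that $T$ splits. Consider the class of an essential outer mark of one of these constituents. By Lemma 4.3 and (4.3), every mark in this class is the outer mark of a constituent in $T$. So these constituents form a balanced family of smaller height. By induction they cancel in pairs. This is impossible, since the expression is reduced.

For nonempty $C$, let $\tau(C)$ be the sum of the twists of the marks with side $C$. It equals $-p/q$, or $-p/q+1/p_1q_1$ if $C$ is a single $(p_1,q_1)$-cable. It is nonzero because $p\nmid q$.

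**Claim 2.** *Let $C$ be nonempty, and let $T\supset C$ be a splitting union of members of the family. Then there is a companion $C'\subset T$, disjoint from $C$, whose inner mark is in the class of the inner mark of $C$. Moreover $\tau(C')=-\tau(C)$.*

By Claim 1, the inner mark of $C$ is essential. By Claim 1 and Lemma 4.3, any mark in its class whose side meets $C$ has side $C$. Since $\tau(C)\ne0$, the class contains a mark whose side $S'$ is disjoint from $C$. Then $C\cup S'$ splits.

By (4.3), $S'$ meets $T$. Its winding number exceeds $w$. So $S'$ is a companion $C'$, or a constituent of a companion $C'$, lying inside a member in $T$. The companions $C$ and $C'$ have the same winding number and are disjoint.

The same reasoning applied to $C'$ gives a side $S''$ of that winding number, disjoint from $C'$, such that $C'\cup S''$ splits. Then
$$(C\cup S')\smallsetminus(C'\cup S'')=C\smallsetminus S''$$
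splits. By Claim 1 it is empty, so $S''=C$. It follows that $C'\smallsetminus S'$ splits, so $S'=C'$.

By Claim 1 and the last part of Lemma 4.3, the class consists exactly of the marks with side $C$ or $C'$. Hence $\tau(C)+\tau(C')=0$, which proves Claim 2.

Now let $J$ be a member of the family that is a $(p,q)$-cable. If $J$ splits, put $T=J$. Otherwise its outer mark is essential. By balance and Lemma 4.3, exactly one other member $J'$, a $(p',q')$-cable, has its outer mark in the same class. In that case $T=J\cup J'$ splits and $pq=-p'q'$. We show that the second alternative holds and that $J'=-J$.

Let $o$ be the odd part of $w$, and put $s=t^{w/o}$. Then $s$ preserves each member. If a union of members splits, the corresponding Lagrangian is $s$-invariant. So every symmetric irreducible factor of the characteristic polynomial of $s$ on that union has even multiplicity.

**Case 1: the members in $T$ have empty companions.** They are nontrivial torus knots. Each polynomial $\Delta_{T_{p,q}}(s^o)$ is a nonconstant squarefree product of cyclotomic polynomials. So $T$ has two members, and they have the same Alexander polynomial. Since $pq=-p'q'$, we get $J'=-J$.

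**Case 2: some member in $T$ has a nonempty companion.** After relabeling, assume that $J$ has the smallest index $p$ among such members. Let $C$ be a lift of its companion, so that $C$ has winding number $pw$. Take $C'$ from Claim 2.

The companions of winding number $pw$ inside $J$ are translates of $C$, and they all have the same value of $\tau$. So $C'$ does not lie in $J$. Hence $J'$ exists and contains $C'$. This forces $p'\le p$, so $p'=p$ and $C'$ is a lift of the companion of $J'$. In particular $q'=-q$.

The inner marks of $C$ and $C'$ lie in one class and have opposite twists. By Lemma 4.3 and (4.3), it follows that the constituents of $C$ and $C'$ together form a balanced family. By induction they cancel in pairs. As the expressions are reduced, each pair has one constituent in $C$ and one in $C'$. Thus $C'=-C$, and $J'=-J$.

In both cases, removing $J$ and $J'$ leaves a balanced family. We may therefore assume that all members are seeds, which is also the base of the induction. The polynomials $\Delta_J(s^o)$ of distinct seeds are coprime. By Lemma 2.1, each has a symmetric irreducible factor of multiplicity one. So each seed occurs an even number of times. Since $J=-J$ for a seed, the proof is complete. ∎

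### 4.4. Proof of Theorem 1.2

Let $J$ be a summand as in (4.2). If it splits, then $\{J\}$ is a balanced family, contrary to Proposition 4.4.

So its outer mark is essential. The marks in its class have winding number one, and are therefore outer marks of summands. Their twists sum to zero, and by Lemma 4.3 there are exactly two of them. Let $J'$ be the other summand. It is clean, so $\{J,J'\}$ is a balanced family. By Proposition 4.4, $J'=-J$.

The two summands have opposite outer twists, so they are different entries of the list $\pm K_1,\dots,\pm K_k$. The knot $K$ does not use both signs of the same $K_i$. Hence $K_i=\pm K_j$ for some $i\ne j$, contrary to the hypothesis. ∎

## 5. Concluding remarks

### 5.1. Other 4-manifolds

The surface enters the proofs only through the manifold $W$ of Section 2.3. So all three theorems hold for surfaces in any topological integral homology ball. They also bound the least $g$ for which $K$ bounds a null-homologous locally flat disk in $B^4\#g(S^2\times S^2)$.

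Integrality is used in Lemma 2.2(1), which excludes eigenvalues of $2$-power order from the torsion of $H_2(X)$. This fails for rational homology balls, as it must, since the cables of $E$ are rationally slice.

### 5.2. Concordance homomorphisms

The stable 4-genus is a seminorm, so the Hahn–Banach theorem applies to it. By Theorem 1.1, there is a homomorphism $\nu$ from the topological concordance group to $\mathbb R$ with $|\nu|\le g_4$ and $\nu(E_{2,1})\ge\frac1{24}$. It does not factor through rational concordance. It would be interesting to construct one explicitly.

### 5.3. What remains open

We do not settle Livingston's question for all knots. For a general hyperbolic piece, we can only bound its contribution to $D$, and this is why Theorem 1.4 requires $p$ to be large. We also do not claim that the constant $\frac1{24}$ is sharp.
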